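\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

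\title[Values of the $u$-invariant]{Examples of fields having any $u$-invariant other than $3$, $5$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Completing the solution of a problem of Kaplansky, we show that every positive integer other than $3$, $5$ and $7$ is the $u$-invariant of a field. The new values are $2^r-3$ and $2^r-1$ for $r\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field of characteristic $\neq 2$. Its $u$-invariant $u(F)$ is the supremum of the dimensions of the anisotropic quadratic forms over $F$. The problem of finding its possible values goes back to Kaplansky \cite{Kap}, who expected the finite ones to be powers of $2$. It is classical that $3$, $5$ and $7$ do not occur \cite[XI.6.8]{La}.

Merkurjev showed that all even values occur \cite{Me}. Odd values are harder to reach. Izhboldin obtained $9$ \cite{Iz}, and Vishik obtained $2^r+1$ for all $r\geq 3$ \cite{Vi}. Recently Karpenko obtained $11$ \cite{K1} and then, in any characteristic, every integer which is not of the form $2^r-1$ or $2^r-3$ \cite{K2}. This leaves open the values $13, 15, 29, 31, 61, 63,\dots$

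We construct a field of $u$-invariant $n$ for every odd $n\geq 11$, by an argument which is the same for all $n$ (Theorem \ref{main}). The finite values of the $u$-invariant are therefore exactly the positive integers other than $3$, $5$ and $7$ (Corollary \ref{cor_main}). Our fields have characteristic zero and cohomological dimension $3$, which is the least possible.

The construction follows the plan used by Beli, Gille and Lee \cite[\S 4]{BGL} to produce groups of type $G_2$ with the same maximal tori, itself a refinement of constructions of Merkurjev and of Garibaldi and Saltman \cite{GS}. One adjoins in turn generic points of the quadrics which have to become isotropic, generic points of Pfister quadrics, and extensions of odd degree, and one checks that a given form survives. In \cite{BGL} the quadrics of the first kind are harmless because of their discriminant. Here they are arbitrary quadrics defined by forms of dimension $n+1$, and they are harmless because of the parity of their dimension.

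To exploit this parity, we keep track of the rational classes on a quadric. This idea is taken from Vishik \cite{Vi}, and as in \cite{Iz} we also keep the index of the even Clifford algebra large. In place of Chow groups we use a deformation of the second Morava $K$-theory over the ring $\ZZ_2[[v]]$. Lavrenov and Sechin \cite{LS} proved that function fields of large quadrics create no new rational classes in Morava $K$-theory itself. In the deformation, the classes which they can create are governed by an ideal of $\ZZ_2[[v]]$. We show that the class of a point is never created, and the reason is that this ideal is not principal.

The geometric input is a computation on a plane in a maximal orthogonal Grassmannian, which is carried out in the appendix.

\section{Rational classes on quadrics}\label{sect_rational}

From now on all fields have characteristic zero and all quadratic forms are nondegenerate. If $X$ is an $F$-variety, $\ol X$ denotes its base change to an algebraic closure $\ol F$.

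\subsection{A cohomology theory of height two}

Put $\Lambda=\ZZ_2[[v]]$, where $\ZZ_2$ is the ring of $2$-adic integers, and let $\fm=(2,v)$ be the maximal ideal. The polynomial $x+y+vxy$ is a formal group law and $\frac12\bigl((x+y)^4-x^4-y^4\bigr)$ is a symmetric $2$-cocycle. Their sum thus satisfies the axioms of a commutative formal group law modulo terms of degree $5$. By Lazard's extension theorem \cite{Laz}, there is a commutative formal group law over $\Lambda$ of the shape
$$
\Phi(x,y)=x+y+vxy+2x^3y+3x^2y^2+2xy^3+(\text{terms of degree}\geq 5).
$$
We fix one and write $\Phi(z,z)=zB(z)$, so that
\begin{equation}\label{eq_B}
B(z)\equiv 2+vz+7z^3 \pmod{z^4}.
\end{equation}

Let $R$ be one of the rings $\Lambda$, $\ZZ_2=\Lambda/(v)$, $\FF_2=\Lambda/\fm$. The law $\Phi$ makes $R$ an algebra over the Lazard ring $\LL$. For a smooth quasi-projective $F$-variety $X$ we put
$$
A(X,R)=\Omega^*(X)\otimes_{\LL}R,
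$$
where $\Omega^*$ is algebraic cobordism. We regard $A(X,R)$ as an ungraded ring. We use the following known facts, see \cite{LM} for (A1)--(A3) and \cite{NZ,VY} for (A4).

\smallskip

\noindent (A1) The theory $A(-,R)$ has pull-backs, projective push-forwards and Chern classes. They satisfy the projection formula and transversal base change, and are compatible with field extensions and with reduction of coefficients. We have $A(\Spec F,R)=R$ and $c_1(\mathcal L\otimes\mathcal L')=\Phi(c_1(\mathcal L),c_1(\mathcal L'))$. The projective bundle formula holds, and the pull-back to a torsor under a vector bundle is bijective. If a section of a vector bundle is transversal to the zero section, the class of its zero locus is the top Chern class.

\smallskip

\noindent (A2) For a smooth closed subvariety $Y\subset X$, the sequence
$$
A(Y,R)\to A(X,R)\to A(X\setminus Y,R)\to 0
$$
is exact. For a dominant morphism $X\to T$ of smooth connected varieties, the restriction from $X$ to the generic fibre is surjective.

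\smallskip

\noindent (A3) We have $\Omega^*(X)\otimes_\LL\ZZ=\CH^*(X)$, and $\Omega^i(X)=0$ for $i>\dim X$. If $X$ is connected, the $\LL$-module $\Omega^*(X)$ is generated by $1$ and the groups $\Omega^i(X)$ with $i\geq 1$.

\smallskip

\noindent (A4) Let $X$ be a split quadric of dimension $2m$ or $2m+1$, with $m\geq 1$. Let $h=c_1(\cO(1))$ and let $l$ be the class of a linear subspace of dimension $m$. The classes $h^i$ and $h^il$, for $0\leq i\leq m$, form an $R$-basis of $A(X,R)$. Moreover $A(X\times Y,R)=A(X,R)\otimes_RA(Y,R)$ for every smooth projective $Y$.

\smallskip

In (A4), the element $\pt=h^ml$ is the class of a rational point, and $h^{m+1}l=0$. For a quadric $X$ over $F$ and an extension $E/F$, an $F$-embedding $\ol F\to\ol E$ identifies $A(\ol X,R)$ with $A(X_{\ol E},R)$.

\begin{definition}
(a) Let $X$ be a smooth projective $F$-variety. An element of $A(\ol X,R)$ is {\it rational} if it comes from $A(X,R)$. If $X$ is a quadric, we call it {\it $E$-rational} if it comes from $A(X_E,R)$.

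\smallskip

\noindent (b) For a quadric $X$, we put
$$
M(X,R)=A(\ol X,R)\big/R[h],
$$
where $R[h]$ is the submodule of polynomials in $h$. We view $M(X,R)$ as an $R[[z]]$-module, with $z$ acting as multiplication by $h$. By (A4) it is generated by $l$.
\end{definition}

\subsection{Split quadrics}

\begin{lemma}\label{lem_split}
Let $d\geq 2$, and let $Q$ and $P$ be quadrics of dimensions $2d+1$ and $2d+2$.

\smallskip

\noindent (1) The generator $l$ identifies $M(Q,R)$ with $R[[z]]/(B(z),z^{d+1})$. In particular $M(Q,\FF_2)=\FF_2[z]/(z^3)$. Linear subspaces of $\ol Q$ of the same dimension have the same class, and the Galois group of $F$ acts trivially on $A(\ol Q,R)$.

\smallskip

\noindent (2) The module $M(P,R)$ is killed by $zB(z)$.
\end{lemma}

\begin{proof}
It suffices to treat $R=\Lambda$.

\smallskip

\noindent (1) Let $\iota:\ol Q\to\PP^{2d+2}$ be the inclusion. We have $\iota_*(1)=c_1(\cO(2))=hB(h)$ and $\iota_*(l)=h^{d+2}$. The images of the basis of (A4) have lowest terms $2h,\dots,2h^{d+1},h^{d+2},\dots,h^{2d+2}$, so $\iota_*$ is injective. This gives the assertions on linear subspaces and on the Galois action, as well as the relation
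\begin{equation}\label{eq_rel}
h^{d+1}=B(h)\,l.
\end{equation}
Thus $\Lambda[h]$ is spanned by $1,h,\dots,h^d$ and the $h^iB(h)l$, which yields the description of $M(Q,\Lambda)$.

\smallskip

\noindent (2) Let $j:Q'\to\ol P$ be a smooth hyperplane section. It meets a linear subspace of dimension $d+1$ transversally in a linear subspace of dimension $d$. By \eqref{eq_rel} we have $j^*(h^{d+1}-B(h)l)=0$. Applying $j_*$ gives $hB(h)l=h^{d+2}$.
\end{proof}

\subsection{Correspondences}

Let $P$ and $X$ be quadrics over $F$, of dimension at least $2$. An element $\alpha\in A(P\times X,R)$ defines an $R$-linear map
$$
\alpha_*:A(\ol P,R)\to A(\ol X,R),\qquad y\mapsto (\mathrm{pr}_X)_*\bigl(\alpha\cdot\mathrm{pr}_P^*(y)\bigr),
$$
which takes rational classes to rational classes. The next lemma is a standard one.

\begin{lemma}\label{lem_generic}
Every $F(P)$-rational element of $A(\ol X,R)$ is equal to $\alpha_*(\pt)$ for some $\alpha\in A(P\times X,R)$.
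\end{lemma}

\begin{proof}
By (A2), a class on $X_{F(P)}$ lifts to some $\alpha\in A(P\times X,R)$. Over $\ol F$ write $\alpha=\sum e_i\otimes y_i$, where $(e_i)$ is the basis of (A4) for $\ol P$ and $e_0=1$. For $i\neq 0$ the class $e_i$ comes from $\Omega^{>0}(\ol P)$, so it vanishes at the generic point and $e_i\cdot\pt=0$. Hence the given class and $\alpha_*(\pt)$ are both equal to $y_0$.
\end{proof}

The following proposition compares a quadric of odd dimension with an arbitrary quadric of the next even dimension. Its proof was suggested by the coaction of the cohomology of an orthogonal group studied in \cite{PS,GLPS}, but does not use the results of these papers.

\begin{proposition}\label{prop_key}
Let $q$ and $p$ be quadratic forms over $F$ of dimensions $2d+3$ and $2d+4$, with quadrics $Q$ and $P$. Assume that $\ind C_0(q)\geq 16$, and that every rational element of $A(\ol Q,\FF_2)$ is a polynomial in $h$. Let $\alpha\in A(P\times Q,\FF_2)$. Then $\alpha_*$ induces an $\FF_2$-linear map $f:M(P,\FF_2)\to M(Q,\FF_2)$, and
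$$
f\bigl(z^jM(P,\FF_2)\bigr)\subset z^jM(Q,\FF_2)\qquad\text{for } j=1,2.
$$
\end{proposition}

\begin{proof}
Each $\alpha_*(h^i)$ is rational, hence a polynomial in $h$, so $f$ is well defined. This is the only use of the second assumption. The map $f$ is unchanged if we replace $F$ by an extension inside $\ol F$. After an extension of degree at most $2$, we may therefore assume that $p$ has trivial discriminant and that $\ind C_0(q)\geq 8$.

We now use Proposition \ref{prop_plane} of the appendix and its notation: a variety $Z$, classes $L_Q$ on $Q\times Z$ and $L_P$ on $P\times Z$, and a morphism $\varphi:\PP^2_{\ol F}\to\ol Z$. Let $x\in\FF_2[z]$. The correspondence $\alpha$ also defines a map $A(P\times Z,\FF_2)\to A(Q\times Z,\FF_2)$. By part (i) of that proposition, it sends $x(h)L_P$ to an element of the form
$$
\sum_i s_ih^iL_Q+\sum_i s_i'h^i,\qquad s_i,s_i'\in A(Z,\FF_2).
$$
We extend scalars to $\ol F$ and pull back by $\varphi$. These operations commute with the action of $\alpha$, and by (ii) they turn the $s_i$ into elements of $\FF_2$. Using (iii), we obtain in $M(Q,\FF_2)\otimes\FF_2[t]/(t^3)$ an identity
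$$
f(x\,l_P)+f(\xi_Px\,l_P)\,t+f(\pi_Px\,l_P)\,t^2=g\cdot(1+\xi_Qt+\pi_Qt^2)\,l_Q
$$
with $g\in\FF_2[z]$. The constant terms give $f(x\,l_P)=g\,l_Q$, and the coefficients of $t^2$ give $f(\pi_Px\,l_P)=\pi_Qg\,l_Q$. Since $l_P$ generates $M(P,\FF_2)$, this means that
$$
f(\pi_Py)=\pi_Qf(y)\qquad\text{for all }y\in M(P,\FF_2).
$$

Recall that $\pi_Q$ is $z$ times a unit of $\FF_2[[z]]$. If the same holds for $\pi_P$, the assertion follows from $f(\pi_P^jy)=\pi_Q^jf(y)$. Otherwise $\pi_P=0$. Then the whole image of $f$ is killed by $z$ in $\FF_2[z]/(z^3)$, so it lies in $z^2M(Q,\FF_2)$.
\end{proof}

\section{Applications to the $u$-invariant}\label{sect_u}

In this section we fix an odd integer $n=2d+3$ with $d\geq 4$. We begin with some commutative algebra.

Put $S=\Lambda[[z]]/(B(z))$. By \eqref{eq_B} and Weierstrass preparation, $B$ is a unit times a monic polynomial $b\in\Lambda[z]$ with $b\equiv z^3$ modulo $\fm$, and $S=\Lambda[z]/(b)$. Thus $S$ is a free $\Lambda$-module with basis $1,z,z^2$, and $z^3\in\fm S$. We write
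\begin{equation}\label{eq_a}
z^d=a_0+a_1z+a_2z^2\quad\text{in }S,\qquad \fa=(a_0,a_1,a_2)\subset\Lambda,
\end{equation}
and we consider the ideal
$$
J=\fm\fa S+a_0zS+\fa z^2S
$$
of $S$. As $d\geq 3$, we have $\fa\subset\fm$ and $J\subset\fm S$.

\begin{lemma}\label{lem_J}
We have $z^{d+1}\in J$ and $z^d\notin J$.
\end{lemma}

\begin{proof}
The first assertion is clear from $z^{d+1}=a_0z+(a_1+a_2z)z^2$. Since $z^3\in\fm S$, we have
$$
J=\fm\fa\ \oplus\ (\fm\fa+a_0\Lambda)\,z\ \oplus\ \fa\,z^2 .
$$
Suppose that $z^d\in J$. Then $a_0\in\fm\fa$, and consequently $a_1\in\fm\fa$. By Nakayama's lemma $\fa=(a_2)$. As $\Lambda$ has dimension $2$, the principal ideal theorem provides a prime $\fp\neq\fm$ containing $\fa$. By \eqref{eq_a}, the monic polynomial $b$ divides $z^d$ over the domain $\Lambda/\fp$, so $b\equiv z^3$ modulo $\fp$. Then $z^3$ divides $B$ modulo $\fp$, and \eqref{eq_B} shows that $\fp$ contains $2$ and $v$. This contradicts $\fp\neq\fm$.
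\end{proof}

Let $q$ be a form of dimension $n$ over $F$, with quadric $Q$. Lemmas \ref{lem_split} and \ref{lem_J} give a $\Lambda$-linear map
$$
\rho:A(\ol Q,\Lambda)\to M(Q,\Lambda)=S/z^{d+1}S\to S/J .
$$
It vanishes on the polynomials in $h$, and $\rho(\pt)=z^d\neq 0$.

\begin{definition}\label{def_adm}
The form $q$ is {\it admissible} if

\smallskip

(a) $\ind C_0(q)\geq 2^d$;

\smallskip

(b) $\rho$ vanishes on all rational elements of $A(\ol Q,\Lambda)$.
\end{definition}

\begin{lemma}\label{lem_adm}
(1) An admissible form is anisotropic.

\smallskip

\noindent (2) Let $k$ be a field. The generic form $q=\sum_{i\leq j}x_{ij}X_iX_j$ of dimension $n$ is admissible over $F_0=k(x_{ij})$.
\end{lemma}

\begin{proof}
(1) If $Q$ has a rational point, then $\pt$ is rational, contrary to (b).

\smallskip

\noindent (2) Let $T$ be the affine space of all quadratic forms on $k^n$, degenerate or not, and let $W\subset T\times\PP^{n-1}$ be the variety of pairs consisting of a form and an isotropic line. Then $W$ is a vector bundle over $\PP^{n-1}$, and $Q$ is the generic fibre of $W\to T$. By (A1) and (A2), the ring $A(Q,\Lambda)$ consists of polynomials in $h$. This gives (b).

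By the Gram--Schmidt process, $q\cong\langle t_1,\dots,t_n\rangle$, where the $t_i$ are algebraically independent over $k$ and $F_0$ is purely transcendental over $k(t_1,\dots,t_n)$. The Clifford algebra of $\langle t_1,\dots,t_n\rangle$ over the latter field is a central localization of the ring of polynomials in $n$ anticommuting variables, which is a domain. Hence $C_0(q)$ is a division algebra. Its degree is $2^{d+1}$, which gives (a).
\end{proof}

The main step is that admissibility survives the three kinds of extensions used in the tower.

\begin{proposition}\label{prop_step}
Let $q$ be an admissible form over $F$. Then $q_E$ is admissible in each of the following cases:

\smallskip

(i) $E=F(p)$, where $p$ is any form of dimension $n+1$;

\smallskip

(ii) $E=F(\psi)$, where $\psi$ is a $4$-fold Pfister form;

\smallskip

(iii) $E/F$ is finite of odd degree.
\end{proposition}

\begin{proof}
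We first check condition (a). Let $D$ be the division algebra Brauer equivalent to $C_0(q)$. Its degree is $2^d$ or $2^{d+1}$. Merkurjev's index reduction theorem (\cite{Me}, \cite[th. 30.5]{EKM}) says that, for a form $\theta$ of dimension at least $3$, the algebra $D_{F(\theta)}$ is a division algebra unless there is an $F$-algebra homomorphism $C_0(\theta)\to D$.

In case (i), the simple quotients of $C_0(p)$ have dimension at least $4^{d+1}$, so $D_E$ is a division algebra if $\deg D=2^d$. If $\deg D=2^{d+1}$, the index drops at most by a factor $2$, because $E$ is quadratic over a purely transcendental extension of $F$. In case (ii), we have $C_0(\psi)\cong M_{128}(F)\times M_{128}(F)$, which has no homomorphism to $D$. In case (iii) the index does not change.

We now check condition (b).

\smallskip

\noindent (i) Let $P$ be the quadric of $p$. By Lemma \ref{lem_generic}, an $E$-rational element of $A(\ol Q,\Lambda)$ has the form $\alpha_*(\pt)$ with $\alpha\in A(P\times Q,\Lambda)$. Multiplying \eqref{eq_a} by $z$ gives a congruence modulo $zB(z)$ in $\Lambda[[z]]$. By Lemma \ref{lem_split}.(2), we therefore have in $A(\ol P,\Lambda)$
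$$
\pt=h^{d+1}l=g(h)+a_0\,hl+a_1\,h^2l+a_2\,h^3l
$$
for some polynomial $g$. The class $\alpha_*(g(h))$ is rational over $F$, so it is killed by $\rho$.

For $j=1,2,3$, let $y_j\in S$ represent the image of $\alpha_*(h^jl)$ in $M(Q,\Lambda)$. Proposition \ref{prop_key} applies to the reduction of $\alpha$ modulo $\fm$. Indeed $\ind C_0(q)\geq 2^d\geq 16$. Moreover every rational element of $A(\ol Q,\FF_2)$ lifts to a rational element of $A(\ol Q,\Lambda)$, so it is a polynomial in $h$ by (b) and the inclusion $J\subset\fm S$. We obtain
$$
y_1\in zS+\fm S,\qquad y_2,\,y_3\in z^2S+\fm S.
$$
Thus $a_0y_1+a_1y_2+a_2y_3$ lies in $J$, that is, $\rho(\alpha_*(\pt))=0$.

\smallskip

\noindent (ii) Let $X$ be the quadric of $\psi$, which has dimension $14$. The following claim is a variant of a result of Sechin and Semenov \cite{SS}.

\begin{claim}
Every element of $A(\ol X,\Lambda)$ is rational.
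\end{claim}

By Lemma \ref{lem_split}.(2) and \eqref{eq_B}, the module $M(X,\FF_2)$ is killed by $z^4$. So $\pt=h^7l$ is a polynomial in $h$ in $A(\ol X,\FF_2)$, and in particular it is rational. Since $\psi$ is hyperbolic over $F(X)$, all elements of $A(\ol X,\FF_2)$ are $F(X)$-rational. By Lemma \ref{lem_generic} they are then rational. The map $A(X,\Lambda)\to A(\ol X,\Lambda)$ is thus surjective modulo $\fm$. Its target is finitely generated, so Nakayama's lemma gives the Claim.

In particular $\pt\in A(\ol X,\Lambda)$ is rational. By Lemma \ref{lem_generic} again, every $E$-rational element of $A(\ol Q,\Lambda)$ is rational over $F$, and hence is killed by $\rho$.

\smallskip

\noindent (iii) Let $y\in A(\ol Q,\Lambda)$ come from a class on $Q_E$, and push that class forward to $Q$. Over $\ol F$ the result is a sum of $[E:F]$ Galois conjugates of $y$, which is $[E:F]\,y$ by Lemma \ref{lem_split}.(1). As $[E:F]$ is a unit of $\Lambda$, the class $y$ is rational over $F$.
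\end{proof}

Recall that a field is {\it $2$-special} if its absolute Galois group is a pro-$2$-group.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero and let $n\geq 11$ be an odd integer. There is a field extension $F/k$ such that:

\smallskip

(1) $u(F)=n$;

\smallskip

(2) $F$ is $2$-special and $\cd(F)=3$.
\end{theorem}

\begin{proof}
We start from the admissible form $q$ over $F_0$ given by Lemma \ref{lem_adm}.(2). Observe that if $q$ is admissible over each field of a chain of extensions of $F_0$, it is admissible over their union. Indeed a cobordism class, or an isomorphism of $C_0(q)$ with a matrix algebra over some algebra, is defined over a finitely generated extension of $F_0$.

Suppose that a field $F_i$ has been constructed, with $q_{F_i}$ admissible. We well-order the set of isometry classes of forms over $F_i$ which have dimension $n+1$ or are $4$-fold Pfister forms. We pass successively to the function fields of these forms, taking unions at limit ordinals. Let $F_i'$ be the resulting field, and let $F_{i+1}$ be the fixed field of a Sylow pro-$2$-subgroup of its absolute Galois group. This field is a directed union of extensions of $F_i'$ of odd degree, and the observation applies equally to directed unions. By Proposition \ref{prop_step} and transfinite induction, $q$ is admissible over $F_i'$ and over $F_{i+1}$.

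Put $F=\bigcup_iF_i$. The form $q_F$ is admissible, hence anisotropic. A form of dimension $n+1$ over $F$ is defined over some $F_i$ and is isotropic over $F_{i+1}$. This proves (1).

A finite Galois extension of $F$ descends to a Galois extension of some $F_i$ with $i\geq 1$, so its group is a $2$-group. Thus $F$ is $2$-special. All $4$-fold Pfister forms over $F$ are isotropic, hence hyperbolic, so $I^4(F)=0$. We now use the isomorphisms $I^r(F)/I^{r+1}(F)\cong H^r(F,\ZZ/2\ZZ)$ of the Milnor conjecture \cite{OVV}. They give $H^4(F,\ZZ/2\ZZ)=0$, whence $\cd(F)\leq 3$ \cite[I, \S 4, prop. 21]{Se}. If we had $\cd(F)\leq 2$, they would give $I^3(F)=0$. But a field with $I^3=0$ and $1<u<\infty$ has even $u$-invariant \cite[XI.6.9]{La}. Therefore $\cd(F)=3$.
\end{proof}

\begin{corollary}\label{cor_main}
A positive integer is the $u$-invariant of a field if and only if it is different from $3$, $5$ and $7$.
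\end{corollary}

\begin{proof}
The three values are excluded by \cite[XI.6.8]{La}. We have $u(\mathbb{C})=1$, the even values are given by \cite{Me}, and the value $9$ is given by \cite{Iz}. Theorem \ref{main} gives all the others.
\end{proof}

\begin{remarks}
(a) The last argument in the proof of Theorem \ref{main} shows that no field of cohomological dimension at most $2$ has odd $u$-invariant greater than $1$. So the dimension $3$ is optimal.

\smallskip

\noindent (b) Unlike \cite{K2}, we do not treat fields of positive characteristic, because the properties (A1)--(A4) are quoted in characteristic zero.
\end{remarks}

\section{Appendix: maximal orthogonal Grassmannians}

Let $d\geq 2$, and let $q$ and $p$ be forms over $F$ of dimensions $2d+3$ and $2d+4$, with quadrics $Q$ and $P$. We assume that $p$ has trivial discriminant. Let $Z_q$ be the variety of maximal totally isotropic subspaces of $q$, and let $Z_p$ be one of the two components of the corresponding variety for $p$. They carry tautological bundles $\cU_q$ and $\cU_p$ of ranks $d+1$ and $d+2$. We put $Z=Z_q\times Z_p$ and denote by
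$$
L_Q\in A(Q\times Z,R),\qquad L_P\in A(P\times Z,R)
$$
the classes of the bundles of lines $\PP(\cU_q)$ and $\PP(\cU_p)$. We write $A(\PP^2,R)=R[t]/(t^3)$, where $t=c_1(\cO(1))$.

\begin{proposition}\label{prop_plane}
Assume that $\ind C_0(q)\geq 8$. There is a morphism $\varphi:\PP^2_{\ol F}\to\ol Z$ such that the following hold.

\smallskip

(i) The $A(Z,\FF_2)$-module $A(Q\times Z,\FF_2)$ is generated by the classes $h^i$ and $h^iL_Q$, for $i\geq 0$.

\smallskip

(ii) The map $\varphi^*$ sends the rational elements of $A(\ol Z,\FF_2)$ into the subring $\FF_2$ of $\FF_2[t]/(t^3)$.

\smallskip

(iii) For $X=Q$ and $X=P$, the image of $\varphi^*(L_X)$ in $M(X,\FF_2)\otimes\FF_2[t]/(t^3)$ has the form
$$
(1+\xi_Xt+\pi_Xt^2)\,l_X,\qquad \xi_X,\pi_X\in\FF_2[z],
$$
where $l_X$ is the class of a maximal linear subspace of $\ol X$. We have $\pi_Q\equiv z$ modulo $z^2$, and either $\pi_P\equiv z$ modulo $z^2$ or $\pi_P=0$.
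\end{proposition}

The proof requires some preparation. We have $\Omega^1(\PP^2)=\ZZ t\oplus\LL^{-1}t^2$ and $\Omega^2(\PP^2)=\ZZ t^2$. The group $\LL^{-1}$ is generated by the coefficient of $xy$ in the universal formal group law, and this coefficient maps to $v\in\Lambda$. Consequently:

\smallskip

\noindent $(*)$ {\it if $i\geq 1$ and an element of $\Omega^i(\PP^2)$ has image $mt^i$ in $\CH^i(\PP^2)$, its image in $A(\PP^2,\ZZ_2)$ is also $mt^i$.}

\smallskip

Next we describe the planes to be used. We work over $\ol F$. Let $\theta$ be $q$ or $p$, with underlying space $V$ and quadric $X$. Write $\theta$ as the sum of a form $\theta_0$ of dimension $5$ or $6$ and of $d-1$ hyperbolic planes. Each component of the variety of maximal totally isotropic subspaces of $\theta_0$ is isomorphic to $\PP^3$, and the determinant of its tautological bundle is $\cO(-2)$. Adding a fixed Lagrangian of the hyperbolic part embeds a suitable component in $\ol Z_\theta$. We call the restriction of this embedding to a plane of $\PP^3$ a {\it standard plane} of $\ol Z_\theta$.

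Let $\cU$ be the restriction of $\cU_\theta$ to a standard plane. The trivial bundle $V$ is filtered with quotients $\cU$, $\cU^\perp/\cU$ and $\cU^\vee$, and the middle one is zero or a trivial line bundle. So $c(\cU)c(\cU^\vee)=1$ in $\CH^*(\PP^2)$. As $c_1(\cU)=-2t$, we get
\begin{equation}\label{eq_chern}
c(\cU)=1-2t+2t^2,\qquad c(V/\cU)=1+2t+2t^2 .
\end{equation}
By $(*)$, these formulas hold in $A(\PP^2,\ZZ_2)$ as well.

\begin{lemma}\label{lem_class}
Over a standard plane, the class of $\PP(\cU)$ in $M(X,\FF_2)\otimes\FF_2[t]/(t^3)$ is $(1+\xi t+\pi t^2)\,l$, where $l$ is the class of a fibre, $\xi,\pi\in\FF_2[z]$, and $\pi\equiv z$ modulo $z^2$.
\end{lemma}

\begin{proof}
We compute with coefficients in $\ZZ_2$. By (A4), we can write in $A(\ol X\times\PP^2,\ZZ_2)$
$$
[\PP(\cU)]=\bigl(1+u_1(h)t+u_2(h)t^2\bigr)\,l+g(h,t)
$$
for some polynomials $u_1$, $u_2$ and $g$. The push-forward of this class to $\PP(V)\times\PP^2$ is
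\begin{equation}\label{eq_push1}
\bigl(1+u_1(h)t+u_2(h)t^2\bigr)\,h^{d+2}+g(h,t)\,hB(h).
\end{equation}

On the other hand, $\PP(\cU)$ is the zero locus of the transversal section of $\cO(1)\otimes V/\cU$ given by the map $\cO(-1)\to V/\cU$. The bundle $V/\cU$ has rank $d+2$ for both $q$ and $p$. Let $x_i$ be its Chern roots and $c_i$ its Chern classes, and write
$$
\Phi(h,x)\equiv h+\omega(h)x+\eta(h)x^2\pmod{x^3},\qquad \omega(0)=1.
$$
The push-forward is then equal to
$$
\prod_i\Phi(h,x_i)=h^{d+2}+h^{d+1}\omega\,c_1+h^d\omega^2c_2+h^{d+1}\eta\,(c_1^2-2c_2).
$$
By \eqref{eq_chern}, this is
\begin{equation}\label{eq_push2}
h^{d+2}+2h^{d+1}\omega(h)\,t+2h^d\omega(h)^2\,t^2 .
\end{equation}

Put $O=\ZZ_2[[z]]/(B(z))$. Since $B\equiv 2+7z^3$ modulo $z^4$ over $\ZZ_2$, the ring $O$ is a discrete valuation ring with uniformizer $z$, in which $2$ has valuation $3$. As $\dim V\geq 2d+3$, comparing the coefficients of $t^2$ in \eqref{eq_push1} and \eqref{eq_push2} gives
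$$
u_2(z)\,z^{d+2}\equiv 2z^d\omega(z)^2\pmod{z^{2d+3}O}.
$$
The right-hand side has valuation $d+3<2d+3$, so $u_2(z)$ has valuation $1$. Since $O/2O=\FF_2[z]/(z^3)$, the reduction $\pi$ of $u_2$ modulo $2$ is congruent to $z$ modulo $z^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_plane}]
(i) Let $V$ be the space of $q$, let $b_q$ be its polar form, and write $\cU$ for the pull-back of $\cU_q$ to $Z$. The form induced by $q$ on the line bundle $\cU^\perp/\cU$ is nondegenerate, so an isotropic line which is not in $\cU$ is not in $\cU^\perp$. We thus have projections
$$
(Q\times Z)\setminus\PP(\cU)\ \longrightarrow\ \PP(V/\cU)\setminus\PP(\cU^\perp/\cU)\ \longrightarrow\ \PP(V/\cU^\perp),
$$
compatible with the bundles $\cO(1)$. Both are torsors under vector bundles. This is clear for the second one. For the first one, the isotropic vectors $x+w$, with $x\notin\cU^\perp$ fixed and $w\in\cU$, are given by the nonconstant affine equation $q(x)+b_q(x,w)=0$.

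By (A1), the rings $A(-,\FF_2)$ of $\PP(\cU)$ and of its complement are both generated over $A(Z,\FF_2)$ by the powers of $h$. Now (i) follows from (A2).

\smallskip

We next choose $\varphi=(\varphi_q,\varphi_p)$. Let $\beta_q$ be the Brauer class of $C_0(q)$, and let $\beta_p$ be the common Brauer class of the two components of $C_0(p)$. We take a standard plane for $\varphi_q$. If $\ind\beta_p\geq 4$, we take a standard plane for $\varphi_p$ and put $\varepsilon=1$. If $\ind\beta_p\leq 2$, we take a constant map for $\varphi_p$ and put $\varepsilon=0$. Assertion (iii) then follows from Lemma \ref{lem_class}, with $\xi_P=\pi_P=0$ when $\varphi_p$ is constant.

For $a,b\in\{0,1\}$, this choice ensures that
\begin{equation}\label{eq_index}
4\ \text{ divides }\ \ind(a\beta_q+b\beta_p)\quad\text{whenever }a+\varepsilon b\text{ is odd}.
\end{equation}
Indeed the classes concerned are $\beta_q$ and $\beta_p$ if $\varepsilon=1$. They are $\beta_q$ and $\beta_q+\beta_p$ if $\varepsilon=0$, and then $\ind(\beta_q+\beta_p)\geq\ind(\beta_q)/2\geq 4$.

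\begin{claim}\label{claim_even}
For $i=1,2$, the image of $\CH^i(Z)$ in $\CH^i(\PP^2_{\ol F})$ under $\varphi^*$ is contained in $2\ZZ\,t^i$.
\end{claim}

If $Y\subset Z$ is an integral closed subvariety of codimension $i\in\{1,2\}$, then $[Y]=\pm c_i([\cO_Y])$ \cite[ex. 15.3.1]{Fu}. So it is enough to show that the total Chern class of $\varphi^*(x)$ is $1$ modulo $2$, for $x$ in a set of generators of a subgroup of $K_0(\ol Z)$ which contains the image of $K_0(Z)$.

The variety $Z$ is projective homogeneous under the simply connected group $\mathrm{Spin}(q)\times\mathrm{Spin}(p)$, which is of inner type. Panin's theorem \cite{Pa} implies that the image of $K_0(Z)$ lies in the subgroup generated by the classes $\ind(\beta)\cdot[\mathcal E]$. Here $\mathcal E$ runs over the homogeneous bundles attached to the irreducible representations of a Levi subgroup, and $\beta$ is the class of the Tits algebra of the character by which the centre of the group acts.

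For each of the two factors, the Levi subgroup is the double cover of a general linear group obtained by extracting a square root of the determinant. This square root corresponds to a line bundle $\mathcal S_q$, respectively $\mathcal S_p$, with square $\det\cU_q^\vee$, respectively $\det\cU_p^\vee$. Hence
$$
\mathcal E=\cW\otimes\mathcal S_q^{\otimes a}\otimes\mathcal S_p^{\otimes b},\qquad a,b\in\{0,1\},
$$
where $\cW$ is associated with $(\cU_q,\cU_p)$ by a representation of $\mathrm{GL}_{d+1}\times\mathrm{GL}_{d+2}$. The centre acts on $\cW$ through characters of the vector representations, whose Tits algebras are split. The bundles $\mathcal S_q$ and $\mathcal S_p$ correspond to a spin and a half-spin weight. Therefore $\beta=a\beta_q+b\beta_p$.

The Chern classes of positive degree of $\cW$ are integral polynomials without constant term in those of $\cU_q$ and $\cU_p$. By \eqref{eq_chern}, their pull-backs by $\varphi$ are even. Also $\varphi^*\mathcal S_q=\cO(1)$ and $\varphi^*\mathcal S_p=\cO(\varepsilon)$. If $r$ is the rank of $\cW$, we get
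$$
c(\varphi^*\mathcal E)^{\ind\beta}\equiv\bigl(1+(a+\varepsilon b)\,t\bigr)^{r\ind\beta}\pmod 2 .
$$
This is $1$ modulo $2$ if $a+\varepsilon b$ is even. If $a+\varepsilon b$ is odd, it is again $1$ modulo $2$, by \eqref{eq_index} and because $(1+t)^4=1$ in $\FF_2[t]/(t^3)$. This establishes the Claim.

\smallskip

We can now prove (ii). By (A3), the $\FF_2$-vector space $A(Z,\FF_2)$ is spanned by $1$ and the images of the groups $\Omega^i(Z)$ with $i\geq 1$. For $i\geq 3$ these groups pull back to zero on $\PP^2$. For $i=1,2$ their images in $A(\PP^2_{\ol F},\FF_2)$ are zero by Claim \ref{claim_even} and $(*)$.
\end{proof}

\end{document}
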